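\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\title{On the Optimality of Affine Strategies in Witsenhausen's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $k>0$ and independent Gaussian vectors $X_0\sim N(0,\Gamma)$, $Z\sim N(0,I)$, Witsenhausen's problem is
\begin{equation}\tag{$\star$}
 \inf_{f,g}\ \E\left[k^2|f(X_0)-X_0|^2+|f(X_0)-g(f(X_0)+Z)|^2\right].
\end{equation}
We determine exactly when it has an affine solution. In every dimension, including the original scalar case, this happens if and only if $k\ge 2$ or
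\begin{equation*}
 \|\Gamma\|^{1/2}\le\frac{1}{(2-\rho)\sqrt{1-\rho^2}},\qquad\text{where } k^2=\rho(2-\rho)(1+\rho)^2,\quad 0<\rho<1.
\end{equation*}
This is a case of a necessary and sufficient condition for a linear strategy to be optimal in any two-stage linear-quadratic-Gaussian team with nondegenerate observation noise. The condition is a matrix inequality in one scalar unknown. Sufficiency comes from an entropy bound, which resembles the duality bound for the stochastic ballistic cost of Barton and Ghoussoub, and necessity from signalling on a rare event.
\end{abstract}
\maketitle

\section{Introduction \& Related works}

In a linear-quadratic-Gaussian (LQG) team, several controllers minimize a common quadratic cost, each on the basis of its own linear observation of Gaussian data and of earlier actions. For convex costs, affine strategies are optimal when no action affects an observation \cite{Radner}, and more generally when each controller knows what was known to those who influence it \cite{HoChu}. Witsenhausen \cite{Wit} showed in 1968 that this can fail with two controllers. The first sees $X_0\sim N(0,\sigma^2)$ and moves it to $X_1=f(X_0)$. The second sees only $Y=X_1+Z$, where $Z$ is an independent standard Gaussian variable, and estimates $X_1$. The cost is
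\begin{equation}\label{eq:wit}
 J(f,g):=\E\left[k^2|X_1-X_0|^2+|X_1-g(Y)|^2\right].
\end{equation}
Witsenhausen proved that a minimizer exists, and that it is not affine when $k\sigma=1$ and $k$ is small. Mitter and Sahai \cite{MS} showed that the ratio of the best affine cost to the optimal cost is unbounded over $(k,\sigma)$.

This raises the question that Bansal and Ba\c{s}ar \cite{BB} put in their title: when is an affine law optimal? They proved that it is optimal for a class of scalar two-stage problems whose cost contains no product of the two controls. The cost \eqref{eq:wit} contains such a product.

Wu and Verd\'u \cite{WV} recast \eqref{eq:wit} as an interpolation over the law $\nu$ of $X_1$:
\begin{equation}\label{eq:interpol}
 \inf_{f,g} J(f,g)=\inf_\nu\left\{k^2W_2^2\big(N(0,\sigma^2),\nu\big)+\operatorname{mmse}(\nu)\right\}.
\end{equation}
Here $W_2$ is the Wasserstein distance, and $\operatorname{mmse}(\nu)$ is the least mean square error in estimating $X_1\sim\nu$ from $X_1+Z$. They showed that affine strategies are beaten when $k<0.564$ and $\sigma$ is large, and left open whether they are beaten for all $k$ and $\sigma$. First-order conditions cannot decide this, because the best affine strategy always satisfies them.

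Information theory has supplied lower bounds. Grover and Sahai \cite{GS} studied the version of \eqref{eq:wit} with $n$ independent coordinates, and found its cost per coordinate as $n\to\infty$ up to a constant factor. Grover, Park and Sahai \cite{GPS} did the same for finite $n$, and Grover, Wagner and Sahai \cite{GWS} sharpened the asymptotic lower bound. Choudhuri and Mitra \cite{CM} gave a characterization of the limit. A lower bound on this limit also holds for $n=1$, so it can be used to certify a scalar strategy. In the other direction, a long block code that beats the affine strategy does not by itself give an improvement for $n=1$.

A structure parallel to \eqref{eq:interpol} appears in the stochastic ballistic transport of Barton and Ghoussoub \cite{BG}. For a diffusion $dX=\beta\,dt+dW$ and a Lagrangian $\ell$, they consider
\begin{equation*}
 \overline B(\nu_0,\mu):=\sup\left\{\E\left[\ip{V}{X_T}-\int_0^T \ell(t,X,\beta)\,dt\right]\ \middle|\ V\sim\mu,\ X_0\sim\nu_0\right\}.
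\end{equation*}
They split this cost into a Wasserstein term and the stochastic transport cost of Mikami and Thieullen \cite{MT}. They then bound it by solutions of a Hamilton-Jacobi-Bellman equation, which for $\ell=\frac12|\beta|^2$ reads
\begin{equation}\label{eq:HJB}\tag{HJB}
 \frac{\partial\phi}{\partial t}+\frac12\Delta\phi+\frac12|\nabla\phi|^2=0.
\end{equation}
Such a solution controls the covariance of a random covector with the endpoint of a controlled diffusion, once the action has been subtracted.

In this paper we answer the question of Bansal and Ba\c{s}ar for two-stage teams, and with it the question of Wu and Verd\'u. Our main bound can be read in ballistic terms. The first controller's departure from a linear strategy plays the part of the drift. The second controller's departure plays the part of the covector. This bound gives a sufficient condition for optimality, and we show that rare events make the same condition necessary.

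The entropy argument behind the sufficient condition is of a classical kind. It is related to the converses in \cite{BB,GWS,CM}, and for $\Gamma=\sigma^2I$ to the regularizing estimates for Wasserstein gradient flows \cite[Chapter 4]{AGS}. The use of large amplitudes on rare events is familiar from feedback coding \cite{SB}. What is new, to our knowledge, is that the two arguments meet. This gives the necessity of the condition, the exact boundary for \eqref{eq:wit}, and the criterion for general teams.

\section{Assumptions \& Main Results}

\subsection{Assumptions}
We consider teams of the following form.
\begin{enumerate}[label=(A\arabic*),start=0]
\item $S\in\R^d$ and $Z\in\R^m$ are independent standard Gaussian vectors.
\item The first controller chooses $U=f(S)\in\R^{p_1}$. The second observes
\begin{equation*}
 Y=CS+HU+Z
\end{equation*}
and chooses $V=g(Y)\in\R^{p_2}$. Here $C$ and $H$ are matrices, and $H\neq0$.
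\item The cost is $J(f,g):=\E\,q(S,Z,U,V)$, where $q$ is a real quadratic form.
\end{enumerate}
A \emph{strategy} is a pair of Borel maps $(f,g)$ for which $U$ and $V$ are square integrable. It is \emph{optimal} if it minimizes $J$ among all strategies.

Let us comment on these assumptions.\\
(A0) is a normalization. Take $S$ to be the whitened observation of the first controller. Take $Z$ to be the whitened part of the second observation that is not explained by $S$ and $U$. We only require that this part have nonsingular covariance. Centred Gaussian data independent of $(S,Z)$ add a constant to the cost.\\
(A1) excludes $H=0$, in which case the team is static.\\
(A2) requires no convexity of $q$.

\begin{remark}
It is enough to discuss linear strategies. The cost of an affine strategy is that of its linear part plus $q(0,0,\E U,\E V)$. If the affine strategy is optimal, this term is nonnegative, since otherwise doubling the constants would lower the cost. So its linear part is optimal as well.
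\end{remark}

\subsection{Notation}
We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. Fix a linear strategy $f(s)=Ls$, $g(y)=Ky$, denoted $(L,K)$, and set
\begin{equation*}
 A:=C+HL,\qquad \Sigma:=I+AA^{\top},\qquad P:=(I+A^{\top}A)^{-1}.
\end{equation*}
Under this strategy the observation is $Y^0:=AS+Z$. Its covariance is $\Sigma$, and $P$ is the conditional covariance of $S$ given $Y^0$. The normalized error of the corresponding linear estimate of $S$ is
\begin{equation*}
 \eps(s,y):=P^{-1/2}s-P^{1/2}A^{\top}y.
\end{equation*}

We measure departures from $(L,K)$ by variables $a\in\R^{p_1}$ and $b\in\R^{p_2}$, through
\begin{equation*}
 u=Ls+a,\qquad y=As+Ha+z,\qquad v=Ky+b.
\end{equation*}
After this substitution the cost has a unique expansion
\begin{equation}\label{eq:normal}
\begin{split}
 q(s,z,u,v)={}&q_0(s,z)+2\ip{a}{M_1s+M_2z}+2\ip{b}{M_3y}\\
 &+2\ip{Bb}{\eps(s,y)}+R(a,b),
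\end{split}
\end{equation}
where $q_0,R$ are quadratic forms and $M_1,M_2,M_3,B$ are matrices. Lemma \ref{lem:normal} justifies this. We call $(L,K)$ \emph{stationary} if $M_1=0$ and $M_3=0$. These are the first-order conditions for $J$ among linear strategies.

\subsection{Main Results}
Our first result reduces optimality among all strategies to a condition in finite dimensions.

\begin{theorem}[Criterion for optimality]\label{thm:criterion}
Assume (A0)--(A2). For a linear strategy $(L,K)$ the following are equivalent.
\begin{enumerate}[label=\rm(\alph*)]
\item $(L,K)$ is optimal.
\item $(L,K)$ is stationary, and $R(a,b)\ge 2|Ha|\,|Bb|$ for all $a,b$.
\item $(L,K)$ is stationary, and there is $\theta\ge0$ such that for all $a$, $b$ and all $e\in\R^d$,
\begin{equation}\label{eq:LMI}
 R(a,b)+2\ip{Bb}{e}+\theta\left(|e|^2-|Ha|^2\right)\ge0.
\end{equation}
\end{enumerate}
\end{theorem}

The \emph{$n$-fold team} consists of $n$ independent copies of $(S,Z)$, with the costs added. Each controller may use all $n$ of its observations in choosing each action.

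\begin{corollary}[Block strategies]\label{cor:block}
Let $n\ge1$. Using $(L,K)$ in every copy is optimal for the $n$-fold team if and only if $(L,K)$ is optimal for a single copy.
\end{corollary}

Thus, whenever a block code of any length beats a linear strategy, a nonlinear strategy of length one already does.

\subsubsection{Witsenhausen's problem}
The function
\begin{equation*}
 h(r):=r(2-r)(1+r)^2
\end{equation*}
increases strictly from $0$ to $4$ on $[0,1]$. For $0<k<2$, define $\rho\in(0,1)$ and $\sigma_c(k)$ by
\begin{equation}\label{eq:curve}
 h(\rho)=k^2,\qquad \sigma_c(k):=\frac1{(2-\rho)\sqrt{1-\rho^2}}.
\end{equation}
For $k\ge2$, put $\rho:=1$ and $\sigma_c(k):=\infty$.

\begin{theorem}[Affine region]\label{thm:wit}
Let $k>0$, and let $\Gamma$ be a positive definite $n\times n$ matrix. Problem $(\star)$ has an optimal affine strategy if and only if $\|\Gamma\|^{1/2}\le\sigma_c(k)$.
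\end{theorem}

As $k$ runs over $(0,2)$, the threshold $\sigma_c(k)$ increases from $\frac12$ to $\infty$. So in the scalar problem \eqref{eq:wit}, an affine strategy is optimal for every $\sigma$ exactly when $k\ge2$, and for every $k$ exactly when $\sigma\le\frac12$. In particular, the range $k<0.564$ of \cite{WV} extends to $k<2$ and no further.

In the affine region the problem is solved completely. For $0\le r<1$ put
\begin{equation*}
 c(r):=k^2+(1-r^2)^2,\qquad \tau(r):=\frac{r\,c(r)}{k^2\sqrt{1-r^2}}.
\end{equation*}

\begin{corollary}[Optimal strategies]\label{cor:unique}
Let $\Gamma=\operatorname{diag}(\sigma_1^2,\dots,\sigma_n^2)$ with $0<\sigma_i\le\sigma_c(k)$. For each $i$ there is a unique $r_i\in(0,1)$ with $r_i\le\rho$ and $\tau(r_i)=\sigma_i$. Up to null sets, the only optimal strategy is
\begin{equation*}
 f_*(x)_i=\frac{k^2}{c(r_i)}\,x_i,\qquad g_*(y)_i=r_i^2\,y_i.
\end{equation*}
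Moreover, every strategy $(f,g)$, with $Y=f(X_0)+Z$, satisfies
\begin{equation}\label{eq:stability}
 J(f,g)-J(f_*,g_*)\ge\frac1{1+\rho}\,\E\big|(1+\rho)(f-f_*)(X_0)-(g-g_*)(Y)\big|^2.
\end{equation}
\end{corollary}

\section{Proofs}

We begin with the expansion of the cost and with the ballistic inequality that controls its one troublesome term.

\begin{lemma}[Expansion of the cost]\label{lem:normal}
Fix a linear strategy $(L,K)$.
\begin{enumerate}[label=\rm(\roman*)]
\item For all $s\in\R^d$ and $y,w\in\R^m$,
\begin{align}
 \eps(s,As+w)&=P^{1/2}(s-A^{\top}w),\label{eq:eps}\\
 |\eps(s,y)|^2+|\Sigma^{-1/2}y|^2&=|s|^2+|y-As|^2.\label{eq:isometry}
\end{align}
The vector $\eps(S,Y^0)$ is standard Gaussian and independent of $Y^0$.
\item The expansion \eqref{eq:normal} exists and is unique.
\item If $(L,K)$ is optimal, then it is stationary.
\item Suppose that $(L,K)$ is stationary. For any strategy $(f,g)$, put $a=f(S)-LS$ and $b=g(Y)-KY$. Then $Y=AS+Ha+Z$ and
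\begin{equation}\label{eq:excess}
 J(f,g)-J(L,K)=\E\big[R(a,b)+2\ip{Bb}{\eps(S,Y)}\big].
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Identity \eqref{eq:eps} follows from $P^{-1}-A^\top A=I$. Next,
\begin{equation*}
 |\eps(s,y)|^2=|s|^2+|As|^2-2\ip{As}{y}+\ip{y}{APA^{\top}y},
\end{equation*}
and $APA^\top=I-\Sigma^{-1}$. This gives \eqref{eq:isometry}. Consequently the linear map
\begin{equation}\label{eq:orth}
 (s,z)\mapsto\big(\eps(s,As+z),\ \Sigma^{-1/2}(As+z)\big)
\end{equation}
is orthogonal on $\R^{d+m}$, and it preserves the standard Gaussian law.

(ii) After the substitution, $q$ is a quadratic form in $(s,z,a,b)$. It splits uniquely into a form in $(s,z)$, a form in $(a,b)$, and bilinear terms. Since \eqref{eq:orth} is invertible, the term pairing $b$ with $(s,z)$ can be written in exactly one way as
\begin{equation*}
 2\ip{b}{M_3(As+z)}+2\ip{Bb}{\eps(s,As+z)}.
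\end{equation*}
Replacing $As+z$ by $y=As+Ha+z$ changes this by a term bilinear in $a$ and $b$, which we absorb into $R$.

(iii) and (iv) Take expectations in \eqref{eq:normal}. We have $\E\,q_0(S,Z)=J(L,K)$. Also $\E\ip{a}{M_2Z}=0$, because $a$ is a function of $S$. This proves (iv).

For (iii), the choice $a=-tM_1S$, $b=0$ changes the cost by $-2t\,\E|M_1S|^2+O(t^2)$. By the independence in (i), the choice $a=0$, $b=-tM_3Y^0$ changes it by $-2t\,\E|M_3Y^0|^2+O(t^2)$. Optimality therefore forces $M_1=0$ and $M_3=0$.
\end{proof}

\begin{prop}[Ballistic inequality]\label{prop:ballistic}
Let $\beta:\R^d\to\R^m$ and $\eta:\R^m\to\R^d$ be Borel maps, and let $Y=AS+\beta(S)+Z$. If $\beta(S)$ and $\eta(Y)$ are square integrable, then
\begin{equation}\label{eq:ballistic}
 \E\left[\ip{\eta(Y)}{\eps(S,Y)}-\tfrac12|\beta(S)|^2\right]\le\tfrac12\,\E|\eta(Y)|^2.
\end{equation}
\end{prop}

\begin{proof}
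Define
\begin{equation*}
 F(s,y):=\ip{\eta(y)}{\eps(s,y)}-\tfrac12|\eta(y)|^2,\qquad \phi(s):=\log\E\,e^{F(s,As+Z)}.
\end{equation*}
Given $Y^0$, the vector $\eps(S,Y^0)$ is standard Gaussian by Lemma \ref{lem:normal}(i). Hence
\begin{equation}\label{eq:one}
 \E\,e^{\phi(S)}=\E\,e^{F(S,Y^0)}=1.
\end{equation}
Now consider the integrable random variable
\begin{equation*}
 G:=F(S,Y)-\ip{\beta(S)}{Z}-\tfrac12|\beta(S)|^2.
\end{equation*}
For $w\in\R^m$ and Borel $\psi\ge0$, a translation in the Gaussian integral gives
\begin{equation*}
 \E\big[\psi(w+Z)e^{-\ip wZ-|w|^2/2}\big]=\E\,\psi(Z).
\end{equation*}
Applying this conditionally on $S$, with $w=\beta(S)$, we get $\E[e^G\mid S]=e^{\phi(S)}$. By \eqref{eq:one}, $\E G\le\E e^G-1=0$. Since $\E\ip{\beta(S)}{Z}=0$, this is \eqref{eq:ballistic}.
\end{proof}

\begin{remark}
The observation $Y$ is the position at time $1$ of the diffusion $dX=\beta(S)\,dt+dW$ started at $AS$. The action of this diffusion is $\frac12|\beta(S)|^2$, so the left side of \eqref{eq:ballistic} is a ballistic cost with covector $\eta(Y)$. The number $\phi(s)$ is the value at $(0,As)$ of the Hopf-Cole solution of \eqref{eq:HJB} with final data $F(s,\cdot)$. Thus the proof can be read as the dual bound of \cite{BG,MT}, with final data chosen so that \eqref{eq:one} holds. For the quadratic Lagrangian this bound is the Gibbs variational principle, and we need no theorem from those papers.
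\end{remark}

\subsection{Two-Stage Teams}
Proposition \ref{prop:ballistic} says that, in mean square, the second controller can extract from $\eps(S,Y)$ at most the size of the shift $Ha$ made by the first. The next lemma shows that any pointwise pattern $(a_0,b_0,e_0)$ with $|e_0|<|Ha_0|$ can in fact be realized on a rare event.

\begin{lemma}[Signalling on a rare event]\label{lem:rare}
Let $(L,K)$ be stationary. Suppose that $a_0,b_0,e_0$ satisfy
\begin{equation*}
 |e_0|<|Ha_0|,\qquad -\delta:=R(a_0,b_0)+2\ip{Bb_0}{e_0}<0.
\end{equation*}
Then $(L,K)$ is not optimal.
\end{lemma}

\begin{proof}
Put
\begin{equation*}
 s_0:=P^{-1/2}e_0+A^{\top}Ha_0,\qquad y_0:=As_0+Ha_0.
\end{equation*}
By \eqref{eq:eps}, $\eps(s_0,y_0)=e_0$. By \eqref{eq:isometry},
\begin{equation}\label{eq:rarer}
 |\Sigma^{-1/2}y_0|^2=|s_0|^2+|Ha_0|^2-|e_0|^2>|s_0|^2.
\end{equation}
For $t\ge1$ consider the strategy
\begin{equation*}
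 f_t(s):=Ls+t\,a_0\mathbf 1_{\{|s-ts_0|\le1\}},\qquad
 g_t(y):=Ky+t\,b_0\mathbf 1_{\{|y-ty_0|\le\sqrt t\}}.
\end{equation*}
Let $I_t$ be the integrand in \eqref{eq:excess} for this strategy. Let $\Omega_t:=\{|S-ts_0|\le1\}$ and $\pi_t:=\Prob(\Omega_t)$. Below, $\kappa$ denotes positive constants that do not depend on $t$. The Gaussian density gives
\begin{equation}\label{eq:pi}
 \pi_t\ge\kappa^{-1}\exp\left(-\tfrac12(t|s_0|+1)^2\right).
\end{equation}

\emph{On $\Omega_t$.} Write $S=ts_0+\xi$, where $|\xi|\le1$. Then $a=ta_0$, and
\begin{equation*}
 Y=ty_0+A\xi+Z,\qquad \eps(S,Y)=te_0+\eps(\xi,A\xi+Z).
\end{equation*}
In particular $|I_t|\le\kappa t^2(1+|Z|)$ on $\Omega_t$. If also $|Z|\le\sqrt t-\|A\|$, then $b=tb_0$, and so
\begin{equation*}
 |I_t+\delta t^2|\le\kappa t(1+|Z|).
\end{equation*}
The noise $Z$ is independent of $\Omega_t$, and $\E\big[(1+|Z|)\mathbf 1_{\{|Z|>\sqrt t-\|A\|\}}\big]\to0$. Therefore
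\begin{equation}\label{eq:gain}
 \E[I_t\mathbf 1_{\Omega_t}]=\pi_t\,t^2\,(-\delta+o(1))\qquad(t\to\infty).
\end{equation}

\emph{Off $\Omega_t$.} Here $a=0$ and $Y=Y^0$. So $I_t$ vanishes outside the event $\Omega_t':=\{|Y^0-ty_0|\le\sqrt t\}$, and on that event $|I_t|\le\kappa t^2(1+|\eps(S,Y^0)|)$. By the independence in Lemma \ref{lem:normal}(i),
\begin{equation*}
 \E\big[|I_t|\mathbf 1_{\Omega_t^c}\big]\le\kappa t^2\,\Prob(\Omega_t').
\end{equation*}
Since $Y^0\sim N(0,\Sigma)$ and $\|\Sigma^{-1/2}\|\le1$, for large $t$ we have
\begin{equation*}
 \Prob(\Omega_t')\le\kappa t^{m/2}\exp\left(-\tfrac12\big(t|\Sigma^{-1/2}y_0|-\sqrt t\,\big)^2\right).
\end{equation*}
By \eqref{eq:rarer} and \eqref{eq:pi}, the right side is $o(\pi_t)$.

Together with \eqref{eq:gain}, this gives
\begin{equation*}
 J(f_t,g_t)-J(L,K)=\pi_t\,t^2\,(-\delta+o(1)),
\end{equation*}
which is negative for large $t$.
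\end{proof}

The two sides are joined by Yakubovich's S-lemma \cite{PT}, which we use in the following form. \emph{Let $q_1,q_2$ be quadratic forms on a finite-dimensional real vector space. Suppose that $q_2$ takes a positive value, and that $q_1\ge0$ wherever $q_2\ge0$. Then $q_1-\theta q_2\ge0$ everywhere for some $\theta\ge0$.}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
(a)$\Rightarrow$(b). The strategy is stationary by Lemma \ref{lem:normal}(iii). Suppose that $R(a_0,b_0)<2|Ha_0|\,|Bb_0|$ for some $a_0,b_0$. This is an open condition and $H\ne0$, so we may assume that $Ha_0\ne0$. Then
\begin{equation*}
 \inf_{|e|<|Ha_0|}\big\{R(a_0,b_0)+2\ip{Bb_0}{e}\big\}=R(a_0,b_0)-2|Ha_0|\,|Bb_0|<0.
\end{equation*}
Lemma \ref{lem:rare} now contradicts (a).

(b)$\Rightarrow$(c). On the space of triples $(a,b,e)$ consider
\begin{equation*}
 q_1:=R(a,b)+2\ip{Bb}{e},\qquad q_2:=|Ha|^2-|e|^2.
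\end{equation*}
The form $q_2$ takes a positive value because $H\neq0$. By (b) and the Cauchy-Schwarz inequality, $q_1\ge0$ wherever $q_2\ge0$. The S-lemma gives \eqref{eq:LMI}.

(c)$\Rightarrow$(a). If $\theta=0$, the left side of \eqref{eq:LMI} is affine in $e$. Hence $B=0$ and $R\ge0$, and (a) follows from \eqref{eq:excess}.

Let $\theta>0$, and let $(f,g)$ be any strategy, with departures $a$ and $b$. Apply Proposition \ref{prop:ballistic} with $\beta=Ha$ and $\eta=-\theta^{-1}Bb$, and multiply by $2\theta$. This yields
\begin{equation*}
 2\,\E\ip{Bb}{\eps(S,Y)}\ge-\theta\,\E|Ha|^2-\theta^{-1}\E|Bb|^2.
\end{equation*}
By \eqref{eq:excess},
\begin{equation}\label{eq:lower}
 J(f,g)-J(L,K)\ge\E\left[R(a,b)-\theta|Ha|^2-\theta^{-1}|Bb|^2\right].
\end{equation}
The integrand is the left side of \eqref{eq:LMI} at $e=-\theta^{-1}Bb$, so it is nonnegative.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:block}]
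The $n$-fold team satisfies (A0)--(A2). For the repeated strategy, all the matrices and forms in \eqref{eq:normal} are direct sums of $n$ copies of the original ones. So stationarity is unchanged, and \eqref{eq:LMI} holds for the sum exactly when it holds for one copy, with the same $\theta$.
\end{proof}

\begin{remark}
When both controls are scalar, write $R=R_{11}a^2+2R_{12}ab+R_{22}b^2$. The inequality in (b) then says that $R_{11},R_{22}\ge0$ and
\begin{equation*}
 \sqrt{R_{11}R_{22}}\ge|R_{12}|+\|H\|\,\|B\|.
\end{equation*}
As a check, take the Gaussian test channel, where $q=k^2u^2+(s-v)^2$ and $Y=U+Z$. For a stationary strategy with $L\neq0$ one finds $R=Pa^2+b^2$ and $B=-\sqrt P$. The condition holds with equality, which recovers the classical optimality of uncoded transmission (see \cite{BB}).
\end{remark}

\subsection{Witsenhausen's Problem}
An orthogonal change of coordinates lets us assume that $X_0=DS$, where $D=\operatorname{diag}(\sigma_1,\dots,\sigma_n)$ and $\sigma_1\ge\dots\ge\sigma_n>0$. We take $U=X_1$ as the first control. Then $(\star)$ satisfies (A0)--(A2) with
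\begin{equation*}
 C=0,\qquad H=I,\qquad q=k^2|u-Ds|^2+|u-v|^2.
\end{equation*}
Its strategies are exactly the pairs of finite cost. We first work out one coordinate.

\begin{lemma}[The scalar expansion]\label{lem:scalar}
Let $n=1$ and $\sigma_1=\sigma$. For $\alpha\ge0$ put $r:=\alpha/\sqrt{1+\alpha^2}$, and consider the linear strategy $L=\alpha$, $K=r^2$.
\begin{enumerate}[label=\rm(\roman*)]
\item The strategy is stationary if and only if $\sigma=\tau(r)$. Moreover,
\begin{equation}\label{eq:RB}
 R(a,b)=c(r)a^2-2ab+b^2,\qquad B=-r.
\end{equation}
\item The inequality $R(a,b)\ge2|a|\,|Bb|$ holds for all $a,b$ if and only if $r\le\rho$.
\item The image under $\tau$ of $\{r\in(0,1):r\le\rho\}$ is $\{\sigma\in(0,\infty):\sigma\le\sigma_c(k)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Here $A=\alpha$ and $P=1-r^2$, so $r\eps(s,y)=\alpha s-r^2y$. With $y=\alpha s+a+z$, it follows that
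\begin{equation*}
 u-v=r\eps(s,y)+a-b,\qquad r\eps(s,y)+a=(1-r^2)(\alpha s+a)-r^2z.
\end{equation*}
Hence
\begin{equation*}
\begin{split}
 q={}&k^2\big((\alpha-\sigma)s+a\big)^2+\big((1-r^2)(\alpha s+a)-r^2z\big)^2\\
 &-2rb\,\eps(s,y)-2ab+b^2.
\end{split}
\end{equation*}
Comparing with \eqref{eq:normal}, we read off \eqref{eq:RB}, together with $M_3=0$ and $M_1=\alpha c(r)-k^2\sigma$. Since $\alpha=r/\sqrt{1-r^2}$, the equation $M_1=0$ is $\sigma=\tau(r)$.

(ii) The worst case is $ab\ge0$. The inequality is therefore equivalent to $c(r)\ge(1+r)^2$. We have
\begin{equation}\label{eq:h}
 (1+r)^2-(1-r^2)^2=h(r),
\end{equation}
so the condition is $h(r)\le k^2$. This means $r\le\rho$.

(iii) The function $\tau$ is continuous on $[0,1)$ and positive on $(0,1)$. Also $\tau(0)=0$ and $\tau(r)\to\infty$ as $r\to1$. This settles the case $k\ge2$.

Let $k<2$ and $0<r\le\rho$. Then $k^2\ge h(r)$, and \eqref{eq:h} gives
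\begin{equation*}
 \frac{c(r)}{k^2}=1+\frac{(1-r^2)^2}{k^2}\le1+\frac{(1-r^2)^2}{h(r)}=\frac1{r(2-r)}.
\end{equation*}
Consequently
\begin{equation*}
 \tau(r)\le\frac1{(2-r)\sqrt{1-r^2}}\le\sigma_c(k),
\end{equation*}
with equality throughout at $r=\rho$. The intermediate value theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wit}]
\emph{Necessity.} Consider an affine first control $U=LS+u_0$, and let $\alpha_1\ge\dots\ge\alpha_n$ be the singular values of $L$. The least error in estimating $U$ from $U+Z$ is $\sum_i\alpha_i^2/(1+\alpha_i^2)$. Von Neumann's trace inequality, $\operatorname{tr}(L^\top D)\le\sum_i\alpha_i\sigma_i$, gives $\E|U-DS|^2\ge\sum_i(\alpha_i-\sigma_i)^2$. So every affine strategy costs at least
\begin{equation*}
 \sum_{i=1}^n\ \min_{\alpha\ge0}\left\{k^2(\alpha-\sigma_i)^2+\frac{\alpha^2}{1+\alpha^2}\right\}.
\end{equation*}
This value is attained by a diagonal strategy whose coordinates have the form considered in Lemma \ref{lem:scalar}.

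If some affine strategy is optimal, then so is this diagonal one. Its first coordinate is then optimal for the scalar problem with $\sigma=\sigma_1$, since otherwise we could improve that coordinate alone. By Theorem \ref{thm:criterion}(b) and Lemma \ref{lem:scalar}(i),(ii), we get $\sigma_1=\tau(r)$ for some $r\in(0,1)$ with $r\le\rho$. By Lemma \ref{lem:scalar}(iii),
\begin{equation*}
 \|\Gamma\|^{1/2}=\sigma_1\le\sigma_c(k).
\end{equation*}

\emph{Sufficiency.} Suppose that $\sigma_1\le\sigma_c(k)$. By Lemma \ref{lem:scalar}(iii), for each $i$ we can choose $r_i\in(0,1)$ with $r_i\le\rho$ and $\tau(r_i)=\sigma_i$. The corresponding diagonal strategy is stationary. For it,
\begin{equation*}
 R(a,b)=\sum_i\big(c(r_i)a_i^2-2a_ib_i+b_i^2\big),\qquad |Bb|^2=\sum_ir_i^2b_i^2.
\end{equation*}
We use the same multiplier $\theta:=\rho(1+\rho)$ in all coordinates. Since $k^2\ge h(\rho)$, identity \eqref{eq:h} gives
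\begin{equation*}
 c(r_i)\ge k^2+(1-\rho^2)^2\ge(1+\rho)^2.
\end{equation*}
Therefore
\begin{equation*}
 c(r_i)-\theta\ge1+\rho,\qquad 1-\frac{r_i^2}{\theta}\ge1-\frac{\rho}{1+\rho}=\frac1{1+\rho},
\end{equation*}
and so
\begin{equation}\label{eq:square}
\begin{split}
 R(a,b)-\theta|a|^2-\theta^{-1}|Bb|^2&\ge(1+\rho)|a|^2-2\ip ab+\frac{|b|^2}{1+\rho}\\
 &=\frac{|(1+\rho)a-b|^2}{1+\rho}.
\end{split}
\end{equation}
Inequality \eqref{eq:lower} holds for any stationary strategy and any $\theta>0$. Together with \eqref{eq:square}, it shows that the diagonal strategy is optimal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unique}]
Choose the $r_i$ as in the preceding proof. Stationarity gives $\alpha_i/\sigma_i=k^2/c(r_i)$, so the diagonal strategy found there is $(f_*,g_*)$. Inequality \eqref{eq:stability} is \eqref{eq:lower} combined with \eqref{eq:square}.

Let $(f,g)$ be optimal. By \eqref{eq:stability},
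\begin{equation*}
 (1+\rho)(f-f_*)(X_0)=(g-g_*)(Y)\qquad\text{almost surely.}
\end{equation*}
The pair $(X_0,Y)$ has a positive density on $\R^{2n}$. By Fubini's theorem, $f-f_*$ and $g-g_*$ are almost everywhere equal to constants $a$ and $(1+\rho)a$. Such constant shifts raise the cost by at least $k^2|a|^2$, so $a=0$.

Thus the optimal strategy is unique. The $r_i$ are then unique as well, because they can be read off from $g_*$.
\end{proof}

\begin{remark}
Outside the affine region, the improving strategy of Lemma \ref{lem:rare} has a simple description in the scalar case. On a short interval of very large values of $X_0$, the first controller moves the state outward. It goes far enough that the resulting observation is much less likely to have come from any other value of $X_0$. The second controller can then recognize this event and correct its estimate.

The gain we obtain is exponentially small in $t^2$, so it would be hard to detect numerically. For example, $h(2/5)>1$ gives $\sigma_c(1)<0.69$. Hence no affine strategy is optimal even at $k=\sigma=1$.

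Our results do not identify the optimal nonlinear strategy, or its cost, when $\sigma>\sigma_c(k)$.
\end{remark}

\end{document}
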